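\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{definition*}{Definition}
\newtheorem{openprob}{Open Problem}

\DeclareMathOperator{\BPM}{BPM}
\DeclareMathOperator{\Demand}{Demand}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Test}{Test}

\title{The Two-Sided Demand Query Complexity\\ of Bipartite Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A demand query names a vertex of a bipartite graph and an ordering of the opposite side, and returns the first neighbour of that vertex in the ordering. We show that when vertices on both sides may be queried, the deterministic complexity of maximum matching is $\widetilde\Theta(n)$, improving on Nisan's bound of $O(n^{3/2})$. A near-linear bound also holds for the assignment problem. As a consequence, the quantum query complexity of bipartite matching in the adjacency array model is $\widetilde\Theta(\sqrt{mn})$.

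Positive answers are charged to a cutting-plane argument. The main work is to bound the negative answers, which we do by winning a deletion game on Hall violators. The version of the model in which only left vertices may be queried is not settled here.
\end{abstract}

\section{Introduction}

The demand query model was introduced by Nisan \cite{Nis21} as a concrete setting in which to study combinatorial algorithms for matching. Augmenting path methods and ascending auctions both learn about their input by asking a single vertex for its most preferred neighbour, and the model charges only for these questions. Nisan showed that $O(n^{3/2})$ queries suffice for a graph with $n$ vertices on each side, mirroring the $O(n^{5/2})$ running time of Hopcroft and Karp \cite{HK73}, and asked whether fewer would do.

Beniamini \cite{Ben22} approached this question through algebraic measures of the bipartite perfect matching function $\BPM_n$. He determined its approximate degree, observed that all his bounds are compatible with a quasi-linear demand query algorithm, and left the existence of such an algorithm as his main open problem.

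In Nisan's definition only left vertices are queried, because they represent the bidders in an auction. He also suggests, as a natural model for graphs, the variant in which any vertex may be queried \cite[footnote to Definition 1]{Nis21}. That variant is our subject.

\begin{definition*}
Let $G$ be a bipartite graph with sides $A$ and $B$, where $|A|=|B|=n$. A \textbf{two-sided demand query} consists of a vertex $z\in A\cup B$ and an ordering of the side opposite to $z$. Its answer is the first neighbour of $z$ in the ordering, or $\bot$ if $z$ is isolated. We write $\Demand_2(\BPM_n)$ for the least depth of a decision tree of such queries that decides whether $G$ has a perfect matching.
\end{definition*}

To our knowledge, no bound better than $O(n^{3/2})$ has been published for this model. Our main result determines its complexity up to logarithmic factors.

\begin{theo}[The Two-Sided Demand Query Complexity of Matching]\label{thm:main}
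For every $n\ge2$,
\[ n\le \Demand_2(\BPM_n)=O(n\log^5 n). \]
A maximum matching can be found deterministically with $O(n\log^6 n)$ two-sided demand queries.
\end{theo}

Thus there is no polynomial barrier for algorithms that may look at the neighbourhoods of both sides. Any polynomially superlinear lower bound in the left-only model would have to exploit the asymmetry of that model. Our algorithm does query right vertices, so it does \emph{not} resolve the question of Nisan and Beniamini as they posed it; see Section~\ref{sec:open}.

The starting point is the cutting-plane method of Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai \cite{BBEMN22}. That method repeatedly proposes an all-zero submatrix witnessing Hall's theorem and asks for an edge refuting it. Only $O(n\log n)$ refutations are needed. However, each may be hidden at any one of $n$ vertices, so the direct simulation by demand queries costs $\widetilde O(n^2)$. The difficulty lies in the queries that find nothing.

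We isolate this difficulty in a \emph{deletion game}, played on an $n\times n$ matrix that initially consists of ones. In each round the adversary names an $s\times t$ submatrix with $s+t>n$. The player picks a single row or column of it. The adversary then either passes, or erases all the ones of that line inside the submatrix. The game ends when the permanent vanishes. The adversary may name a different submatrix in every round, and a single erasure may remove just one entry.

\begin{theo}[The Deletion Game]\label{thm:game}
The player has a deterministic strategy under which at most $O(n\log^5 n)$ erasures occur.
\end{theo}

The strategy maintains vertex prices, together with a small number of partitions of the vertices at each of logarithmically many scales. These define a weight for every surviving entry, and a potential function of size $\widetilde O(n)$. We prove that for every submatrix named by the adversary, one of three things holds: refining a partition lowers the potential, shifting the prices lowers the potential, or some line of the submatrix carries substantial weight. In the last case the player picks that line.

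The same potential handles costs. Here a demand query has its usual economic meaning: it posts prices on the side opposite to $z$, and returns an edge at $z$ minimizing cost plus price, along with the cost of that edge.

\begin{theo}[The Assignment Problem]\label{thm:assign}
If the edges have integer costs in $[0,W]$, where $W\ge1$ and $n\ge2$, then $O(n\log^8(nW))$ deterministic two-sided demand queries suffice to find a perfect matching of minimum cost, or to determine that none exists.
\end{theo}

Beniamini \cite{Ben22} observed that a demand query can be simulated by Grover search. Our algorithms remain efficient when each adjacency list is cut into short pieces that are queried separately. This makes the simulation optimal at every edge density.

\begin{theo}[The Quantum Query Complexity of Matching in Adjacency Arrays]\label{thm:quantum}
Let $n\le m\le n^2$. In the adjacency array model, the bounded-error quantum query complexity of maximum matching in bipartite graphs with $n$ vertices on each side and at most $m$ edges is $\widetilde\Theta(\sqrt{mn})$.
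\end{theo}

\subsection{Related Work}

The closest earlier work is \cite{BBEMN22}. It solves bipartite matching with $O(n\log^2 n)$ bits of two-party communication, with as many OR queries on arbitrary sets of pairs, and with $\widetilde O(n^{3/2})$ quantum queries to the adjacency matrix. It also covers independent set queries, which test for an edge between two \emph{sets} of vertices, and it lists demand queries as its first open problem. Lemma~\ref{lem:cut} below is their argument; what we add is the reduction of one of the two sets to a single vertex. Mehra, Mukhopadhyay and Shah \cite{MMS26} recently studied approximate matching with few rounds of demand queries, and they describe a near-linear exact algorithm as still out of reach.

In the adjacency array model, Beigi and Taghavi \cite{BT20} gave an algorithm making $O(n^{3/4}\sqrt{m+n})$ quantum queries, building on Lin and Lin \cite{LL16}.

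Several ideas in our proof have precedents. Charging the two possible answers of an oracle to an inner and an outer approximation appears in work of Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJLPY22} on decomposable convex optimization. Their bound is governed by the sum of the dimensions of the summands, which would be $n^2$ here. Charging a cut to its smaller side through the function $|Q|\log|Q|$ is the standard analysis of expander decompositions \cite{KVV04}. Lowering a barrier function by shifting vertex potentials across a cut is used in the dual flow algorithm of van den Brand et al.\ \cite{BCK24}, and in the work of Li and Wice \cite{LW26} on balancing directed cuts. The combination of these ingredients in Section~\ref{sec:game} is, as far as we know, new.

\section{Preliminaries and Notation}

\subsection{Graphs, Cuts and Prices}

Logarithms are to base $2$, and $V=A\cup B$. Each edge $ab$, with $a\in A$ and $b\in B$, has an integer cost $c(ab)\in[0,W]$. An unweighted graph is the case $W=0$. For $y:V\to\mathbb R$ and $X\subseteq V$, define
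\[ \val(y)=\sum_{a\in A}y(a)-\sum_{b\in B}y(b),\qquad \df(X)=|X\cap A|-|X\cap B|. \]
Since $|A|=|B|$, we have
\begin{equation}\label{eq:levels}
\val(y)=\int_{-\infty}^{\infty}\df\bigl(\{v: y(v)>\theta\}\bigr)\,d\theta .
\end{equation}
We say that $y$ \emph{violates} the edge $ab$ if $y(a)-y(b)>c(ab)$. If $y$ violates no edge, then every perfect matching costs at least $\val(y)$.

\subsection{Ports and Tests}

We work in a slightly more general model. Each vertex owns one or more \emph{ports}, and there are $N\ge 2n$ ports in total. Each edge is held by one port of each of its two endpoints. The algorithm knows the owner of every port, and accesses the graph through a single operation.

\begin{definition*}
For a port $i$ and $y:V\to\mathbb R$, the operation $\Test(i,y)$ returns some edge held by $i$ that is violated by $y$, together with its cost, or reports that there is none.
\end{definition*}

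When every vertex owns one port, a test is one two-sided demand query. At $a\in A$ we ask for the edge minimizing $c(ab)+y(b)$, and at $b\in B$ for the edge minimizing $c(ab)-y(a)$. In an unweighted graph this amounts to ordering the opposite side by $y$.

A \emph{candidate} is a triple $e$ consisting of a left port, a right port and a cost $c(e)\in\{0,\dots,W\}$. The owners of its two ports are denoted $a(e)$ and $b(e)$. We regard a candidate as a possible edge, so every edge of $G$ is a candidate. Our algorithms maintain a set $H$ of known edges and a set $U$ of candidates that have not been ruled out. Initially $H$ is empty and $U$ contains all candidates, and at all times $H\subseteq G\subseteq U$.

We identify a set $X\subseteq V$ with the set of ports owned by its vertices, and write
\[ X^+=\{e\in U: a(e)\in X,\ b(e)\notin X\},\qquad X^-=\{e\in U: a(e)\notin X,\ b(e)\in X\}. \]
We also write $\partial X=X^+\cup X^-$. For $F\subseteq U$ and a port $i$, let $F(i)$ be the set of candidates in $F$ that use $i$.

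\subsection{Cutting Planes}

\begin{fact}[Gr\"unbaum \cite{Gru60}]\label{fact:grunbaum}
A halfspace containing the centroid of a convex body contains at least a $1/\mathrm e$ fraction of its volume.
\end{fact}

For an integer $\tau\ge0$, let
\[ P_\tau(H)=\bigl\{y\in[0,\tau+3]^V:\ y\text{ violates no edge of }H,\ \val(y)\ge\tau+\tfrac12\bigr\}. \]

\begin{lemma}[following \cite{BBEMN22}]\label{lem:cut}
If $H$ has no perfect matching of cost at most $\tau$, then $P_\tau(H)$ has volume at least $(4n)^{-2n}$. Consequently, if every edge added to $H$ is violated by the current centroid of $P_\tau(H)$, then after $O(n\log(n(\tau+2)))$ additions $H$ has such a matching.
\end{lemma}

\begin{proof}
Give the pair $ab$ the cost $c'(ab)=\min\{c(ab),\tau+1\}$ if $ab\in H$, and $c'(ab)=\tau+1$ otherwise. Every perfect matching of the complete bipartite graph has $c'$-cost at least $\tau+1$. By linear programming duality, there is a $y$ with $y(a)-y(b)\le c'(ab)$ for all pairs, and with equality along some perfect matching. In particular $\val(y)\ge\tau+1$.

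Along that matching $y(a)\ge y(b)$. So the maximum of $y$ is attained in $A$, its minimum is attained in $B$, and the two differ by at most $\tau+1$. Translate $y$ so that its values lie in $[1,\tau+2]$. Lowering each left coordinate and raising each right coordinate, by any amounts in $[0,\frac1{4n}]$, gives a point of $P_\tau(H)$. This proves the volume bound.

The initial volume is at most $(\tau+3)^{2n}$, and by Fact~\ref{fact:grunbaum} each addition multiplies it by at most $1-1/\mathrm e$. The second claim follows.
\end{proof}

\section{The Deletion Game}\label{sec:game}

This section contains the proof of Theorem~\ref{thm:game}. We first define the potential function. We then prove the main lemma, in a form general enough for Section~\ref{sec:assign}.

\subsection{The Potential Function}

Let $R$ be the least integer such that $R\ge4$ and $2^R\ge N^2(W+1)$. In particular $|U|\le 2^R$ and $N\le2^R$. Let $\Lambda$ be the least power of two that is at least $R+4$, and put
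\[ \varepsilon=\frac1{4R\Lambda},\qquad E=(R+1)(RN\log N+1). \]
The \emph{scales} are the numbers $\sigma=1,2,4,\dots,2^R$.

A \emph{state} consists of the set $U$, a price vector $p:V\to\mathbb Z$, and, for each scale $\sigma$, a list of $R$ partitions of the set of ports. The \emph{slack} of a candidate is
\[ s(e)=s_0(e)-p(a(e))+p(b(e)), \]
where the offsets $s_0(e)\ge0$ are fixed real numbers. In the unweighted case they are all zero.

Let $\cov_\sigma(e)\in\{0,\dots,R\}$ be the number of partitions at scale $\sigma$ in which the two ports of $e$ lie in the same part. We define the \emph{weight} of $e$ at scale $\sigma$, and the \emph{force} of $e$, by
\[ w_\sigma(e)=2^{-s(e)/\sigma-\cov_\sigma(e)},\qquad \phi(e)=\sum_\sigma \frac{w_\sigma(e)}{\sigma}. \]
Both extend to sets of candidates by summation. Up to a constant factor, the force is the rate at which the weights of $e$ change with its slack. For a partition $\pi$, let $\Ent(\pi)=\sum_{Q\in\pi}|Q|\log|Q|\ge 0$.

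\begin{definition*}
The \textbf{potential} of a state is
\[ \Phi=-\val(p)+\sum_\pi\Ent(\pi)+\sum_\sigma w_\sigma(U), \]
where $\pi$ ranges over all $R(R+1)$ partitions in the state.
\end{definition*}

In the \emph{initial state}, $p=0$ and every partition has a single part. Every weight is then at most $2^{-R}$, and so
\begin{equation}\label{eq:init}
\Phi\le (R+1)RN\log N+(R+1)=E .
\end{equation}

\subsection{The Three Moves}

Given $X\subseteq V$ and $F\subseteq X^+$, we consider three ways to change the state.
\begin{itemize}
\item A \emph{split} picks one partition and replaces each of its parts $Q$ by $Q\cap X$ and $Q\setminus X$, discarding empty sets.
\item A \emph{shift} adds $1$ to $p(v)$ for every $v\in X$.
\item A \emph{deletion} picks a port $i$ and removes $F(i)$ from $U$.
\end{itemize}
Splits and shifts need no information about $G$. We call a port $i$ \emph{heavy for $F$} if $\sum_\sigma w_\sigma(F(i))\ge\varepsilon$. A deletion at a heavy port lowers $\Phi$ by at least $\varepsilon$.

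\begin{lemma}\label{lem:cover}
Suppose that no split along $X$ lowers $\Phi$ by $1$ or more. Then for each scale $\sigma$ there is a set $C_\sigma$ of ports such that
\begin{enumerate}
\item[(i)] $|C_\sigma|\le R\cdot w_\sigma(\partial X)$, and
\item[(ii)] every $e\in\partial X$ with $\cov_\sigma(e)\ge1$ uses a port of $C_\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a partition $\pi$ at scale $\sigma$. In each part $Q$, mark the smaller of $Q\cap X$ and $Q\setminus X$, breaking ties arbitrarily. Let $\mu$ be the total number of marked ports.

If $u$ ports of $Q$ are marked, then splitting $Q$ lowers $\Ent(\pi)$ by $|Q|\,h(u/|Q|)$, where $h$ is the binary entropy function. This is at least $2u$, since $h(x)\ge2x$ on $[0,\frac12]$. The only weights affected by the split are those of candidates in $\partial X$ at scale $\sigma$, and each of these at most doubles. Hence the split changes $\Phi$ by at most $-2\mu+w_\sigma(\partial X)$.

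If $\mu>w_\sigma(\partial X)$, this change is less than $-\mu\le-1$, contrary to assumption. So $\mu\le w_\sigma(\partial X)$. Let $C_\sigma$ be the set of ports marked in at least one of the $R$ partitions at scale $\sigma$. Then (i) holds.

For (ii), the two ports of $e$ lie in a common part, and on opposite sides of $X$. One of them is therefore marked.
\end{proof}

The next lemma is the heart of the argument. If no port is heavy, then the force on $F$ is small compared to the force on the whole cut. The proof bounds the weight at each scale using the covering set of a larger scale.

\begin{lemma}\label{lem:force}
Let $F\subseteq X^+$. Suppose that no split along $X$ lowers $\Phi$ by $1$ or more, and that no port is heavy for $F$. Then
\[ \phi(F)\le\tfrac14\phi(\partial X)+\tfrac14 . \]
\end{lemma}

\begin{proof}
Take the sets $C_\sigma$ from Lemma~\ref{lem:cover}. We first claim that every $e\in F$ with $s(e)\le\sigma$ uses a port of $C_\sigma$. Otherwise $\cov_\sigma(e)=0$, so $w_\sigma(e)\ge\frac12\ge\varepsilon$, and both ports of $e$ would be heavy.

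Now consider a scale $\sigma$ with $\Lambda\sigma\le2^R$, so that $\Lambda\sigma$ is also a scale. By the claim, every candidate of $F$ with slack at most $\Lambda\sigma$ uses a port of $C_{\Lambda\sigma}$. No port is heavy, so these candidates have total $w_\sigma$-weight at most $\varepsilon|C_{\Lambda\sigma}|$. Every other candidate has $w_\sigma$-weight at most $2^{-\Lambda}$, and $|U|\,2^{-\Lambda}\le\frac1{16}$. Therefore
\[ \frac{w_\sigma(F)}{\sigma}\le \frac{\varepsilon R\, w_{\Lambda\sigma}(\partial X)}{\sigma}+\frac1{16\sigma}
=\frac14\cdot\frac{w_{\Lambda\sigma}(\partial X)}{\Lambda\sigma}+\frac1{16\sigma}. \]
Summed over these scales, the right-hand side is at most $\frac14\phi(\partial X)+\frac18$.

The remaining scales are powers of two with $\sigma\ge 2^{R+1}/\Lambda$, so their reciprocals sum to at most $\Lambda/2^R$. At every scale $w_\sigma(F)\le\varepsilon N$, again because no port is heavy. These scales thus contribute at most $\varepsilon N\Lambda/2^R\le\frac1{4R}\le\frac18$.
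\end{proof}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $X\subseteq V$, let $F\subseteq X^+$, and let $F'=X^+\setminus F$. If $\df(X)>4\phi(F')$, then at least one of the following holds.
\begin{enumerate}
\item[(a)] Some split along $X$ lowers $\Phi$ by at least $1$.
\item[(b)] The shift along $X$ lowers $\Phi$ by at least $\frac13$.
\item[(c)] Some port is heavy for $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (a) and (c) fail. Since $\phi(\partial X)=\phi(F)+\phi(F')+\phi(X^-)$, Lemma~\ref{lem:force} gives
\begin{equation}\label{eq:F}
\phi(F)\le\tfrac13\bigl(\phi(F')+\phi(X^-)+1\bigr).
\end{equation}
The shift raises $\val(p)$ by $\df(X)$. It lowers the slack by $1$ on $X^+$, raises it by $1$ on $X^-$, and changes no other slack. So at scale $\sigma$ the weights on $X^+$ are multiplied by $2^{1/\sigma}$, and those on $X^-$ by $2^{-1/\sigma}$.

For $0\le x\le1$ we have $2^x-1\le x$ and $1-2^{-x}\ge x/2$. Using these inequalities and then \eqref{eq:F}, the change in $\Phi$ is at most
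\[ -\df(X)+\phi(F)+\phi(F')-\tfrac12\phi(X^-)\ \le\ -\df(X)+\tfrac43\phi(F')+\tfrac13\ \le\ -\tfrac23\df(X)+\tfrac13 . \]
As $\df(X)$ is a positive integer, this is at most $-\frac13$.
\end{proof}

\subsection{Putting It Together}

We state the game in the language of ports, with $W=0$. In each round the adversary names a set $X\subseteq V$ with $\df(X)\ge1$. The player names a port $i$, and the adversary either passes or removes $X^+(i)$ from $U$. The game ends when $U$ has no perfect matching. With one port per vertex this is the game of the introduction: the named submatrix has rows $X\cap A$ and columns $B\setminus X$, and these number $n+\df(X)$ in total.

\begin{theorem}[Theorem~\ref{thm:game}, restated]\label{thm:gameports}
The player has a deterministic strategy under which at most $O(N\log^5N)$ removals occur.
\end{theorem}

\begin{proof}
The player begins in the initial state, with $s_0=0$. We first bound the potential from below. If $U$ contains a perfect matching $M$, then $-\val(p)=\sum_{e\in M}s(e)$. Since $t+2^{-t}\ge0$ for all real $t$,
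\begin{equation}\label{eq:lower}
\Phi\ \ge\ \sum_{e\in M}\bigl(s(e)+w_1(e)\bigr)\ \ge\ \sum_{e\in M}\bigl(s(e)+2^{-s(e)-R}\bigr)\ \ge\ -nR .
\end{equation}

Given $X$, the player applies Lemma~\ref{lem:main} with $F=X^+$ and $F'=\emptyset$. As long as (a) or (b) holds, the player performs the corresponding split or shift. By \eqref{eq:lower} this happens only finitely often. Then (c) holds, and the player names a heavy port.

The potential never increases, and each removal lowers it by at least $\varepsilon$. By \eqref{eq:init} and \eqref{eq:lower}, the number of removals is at most $(E+nR)/\varepsilon+1$. Here $R$ and $\Lambda$ are $O(\log N)$, so $E=O(N\log^3N)$ and $1/\varepsilon=O(\log^2N)$.
\end{proof}

\section{The Bounds on $\Demand_2(\BPM_n)$}

\begin{theorem}\label{thm:ports}
In an unweighted graph with $N$ ports, $O(N\log^5N)$ deterministic tests suffice to find a perfect matching or to determine that none exists. A maximum matching can be found with $O(N\log^6N)$ tests.
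\end{theorem}

\begin{proof}
We run the player of Theorem~\ref{thm:gameports} against an adversary driven by cutting planes. If $H$ has a perfect matching, we output it. If $U$ has none, then neither does $G$, and we stop. Otherwise we perform the following step and repeat.
\begin{enumerate}
\item Let $y$ be the centroid of $P_0(H)$. Since $\val(y)>0$, by \eqref{eq:levels} some level set $X=\{v:y(v)>\theta\}$ has $\df(X)\ge1$. Every candidate in $X^+$ is violated by $y$.
\item Name $X$ to the player, obtain a port $i$, and call $\Test(i,y)$.
\item If the test returns an edge, add it to $H$ and pass. Otherwise no candidate of $X^+(i)$ is an edge of $G$, and we remove $X^+(i)$ from $U$.
\end{enumerate}
By Lemma~\ref{lem:cut}, at most $O(n\log(2n))$ tests return an edge. By Theorem~\ref{thm:gameports}, at most $O(N\log^5N)$ tests do not.

To decide whether $G$ has a matching of size $k$, add $n-k$ new vertices to each side, each joined to all the original vertices of the opposite side. The new graph has a perfect matching if and only if $G$ has a matching of size $k$, and the former contains the latter. Give every vertex one new port, holding its new edges. Tests at these ports need no access to $G$, and there are at most $3N$ ports in total. Binary search on $k$ completes the proof.
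\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are the case $N=2n$ of Theorem~\ref{thm:ports}. For the lower bound, run any correct decision tree on a graph that has a perfect matching. The subgraph formed by the returned edges produces the same answers, so it must also have a perfect matching. Hence at least $n$ queries were made.
\end{proof}

\section{The Assignment Problem}\label{sec:assign}

With costs, a level set of the centroid may be crossed by candidates that the centroid does not violate. Finding such an edge would not advance the cutting-plane method. We place these candidates in the set $F'$ of Lemma~\ref{lem:main}, and work in short phases to keep their force small.

\begin{theorem}\label{thm:weighted}
Let $0\le\tau\le nW$ be an integer. With $O(NR^7)$ deterministic tests one can find a perfect matching of cost at most $\tau$, or determine that none exists.
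\end{theorem}

\begin{proof}
We stop as soon as $H$ has a perfect matching of cost at most $\tau$. Between phases we maintain a vector $q:V\to\mathbb R$ that violates no candidate in $U$, starting from $q=0$. Its \emph{gap} is $g=\tau+\frac12-\val(q)$. If $g<\frac12$, then every perfect matching of $G$ costs more than $\tau$, and we stop. Otherwise we run a phase.

\medskip\noindent\underline{Starting a phase.}
Keep the current $H$ and $U$, and set
\[ \eta=\frac{g}{16\Lambda E},\qquad s_0(e)=\frac{c(e)-q(a(e))+q(b(e))}{\eta}\ \ge0 . \]
Reset $p$ and the partitions to the initial state. The phase lasts as long as $\val(p)<E$. The potential never increases during a phase, so by \eqref{eq:init}, before each step we have
\begin{equation}\label{eq:phase}
-E<\Phi\le E\qquad\text{and}\qquad \sum_\sigma w_\sigma(U)\le\Phi+\val(p)<2E .
\end{equation}

\medskip\noindent\underline{Choosing a cut.}
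Let $y$ be the centroid of $P_\tau(H)$, and let $d=(y-q)/\eta-p$. Then
\[ \val(d)\ge g/\eta-E>12\Lambda E . \]
By the definition of slack, $y$ violates a candidate $e$ if and only if $d(a(e))-d(b(e))>s(e)$. Let $X_\theta=\{v:d(v)>\theta\}$, and let $F'_\theta$ be the set of candidates in $X_\theta^+$ that $y$ does not violate. A candidate $e$ belongs to $F'_\theta$ for a set of values $\theta$ of measure at most $\max\{s(e),0\}$. Hence
\[ \int\phi(F'_\theta)\,d\theta\ \le\ \sum_\sigma\sum_{e\in U}w_\sigma(e)\,\frac{\max\{s(e),0\}}{\sigma}. \]
By \eqref{eq:phase}, the terms with $s(e)\le\Lambda\sigma$ contribute at most $2\Lambda E$. Each of the other terms is at most $\Lambda2^{-\Lambda}$, because $x2^{-x}$ is decreasing for $x\ge2$. Together they contribute at most $(R+1)2^R\Lambda2^{-\Lambda}\le\Lambda E$.

The integral is thus at most $3\Lambda E$, which is less than $\val(d)/4$. Applying \eqref{eq:levels} to $d$, we find a $\theta$ with $\df(X_\theta)>4\phi(F'_\theta)$.

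\medskip\noindent\underline{Making a step.}
Apply Lemma~\ref{lem:main} to $X=X_\theta$ and $F=X_\theta^+\setminus F'_\theta$. If (a) or (b) holds, perform the corresponding split or shift. Otherwise take a heavy port $i$ and call $\Test(i,y)$. If the test returns an edge, add it to $H$. If it does not, delete $F(i)$; this is valid because $y$ violates every candidate in $F$.

Every step that does not add an edge lowers $\Phi$ by at least $\varepsilon$. By \eqref{eq:phase}, a phase contains at most $2E/\varepsilon+1=O(NR^5)$ such steps.

\medskip\noindent\underline{Ending a phase.}
A shift raises $\val(p)$ by at most $n\le E$. So the phase ends with $E\le\val(p)<2E$, and with total weight less than $3E$. Every $e\in U$ then satisfies
\[ 2^{-s(e)-R}\le w_1(e)\le 3E\le 3(R+1)(R^2+1)2^R\le 2^{3R}, \]
where the last inequality uses $R\ge4$. That is, $s(e)\ge-4R$. The vector
\[ q'=q+\eta\,(p-4R\cdot\mathbf 1_A) \]
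therefore violates no candidate in $U$. Since $4Rn\le2RN\le E/2$, we have
\[ \val(q')-\val(q)\ge\frac{\eta E}2=\frac{g}{32\Lambda}. \]
We replace $q$ by $q'$.

\medskip\noindent\underline{Counting the tests.}
Each phase multiplies the gap by at most $1-\frac1{32\Lambda}$. The gap starts at $\tau+\frac12$, so there are $O(\Lambda\log(\tau+2))=O(R^2)$ phases. This accounts for $O(NR^7)$ tests that return no edge. By Lemma~\ref{lem:cut}, the entire run contains $O(nR)$ tests that do return one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:assign}]
Take $N=2n$, so that $R=O(\log(nW))$, and apply Theorem~\ref{thm:weighted} in a binary search over $\tau\in\{0,\dots,nW\}$.
\end{proof}

\section{Quantum Queries to Adjacency Arrays}

In the adjacency array model \cite{DHHM06} the degrees of the vertices are given. A query $(z,j)$, which may be made in superposition, returns the $j$-th neighbour of $z$, the neighbours being listed in an arbitrary order. The next two propositions prove Theorem~\ref{thm:quantum}.

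\begin{proposition}
A maximum matching can be found with $O(\sqrt{mn}\log^7n)$ quantum queries.
\end{proposition}

\begin{proof}
Cut each array into consecutive blocks of at most $\lceil m/n\rceil$ entries, and let each block be a port. An isolated vertex gets one empty port. There are $N\le4n$ ports.

A test searches one block for an entry satisfying a known predicate. Grover's algorithm \cite{Gro96,BBHT98} performs such a search with $O(\sqrt{m/n})$ queries and constant error. With $O(\log n)$ repetitions the error falls below any fixed inverse polynomial. The claim follows from Theorem~\ref{thm:ports} and a union bound over its $O(n\log^6n)$ tests.
\end{proof}

If the arrays also list costs, the same simulation applied to Theorem~\ref{thm:weighted} solves the assignment problem with $\sqrt{mn}\cdot\log^{O(1)}(nW)$ queries.

For the lower bound we use the following special case of the adversary method.

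\begin{fact}[Ambainis \cite{Amb02}]\label{fact:adv}
Let $Y_0$ and $Y_1$ be nonempty sets of bit strings. Suppose that each string of $Y_0$ is at Hamming distance $1$ from at least $\mu_0$ strings of $Y_1$, and each string of $Y_1$ is at distance $1$ from at least $\mu_1$ strings of $Y_0$. Then distinguishing $Y_0$ from $Y_1$ with bounded error requires $\Omega(\sqrt{\mu_0\mu_1})$ quantum queries.
\end{fact}

\begin{proposition}
Computing the size of a maximum matching requires $\Omega(\sqrt{mn})$ quantum queries.
\end{proposition}

\begin{proof}
Assume $n\ge4$. Let $\Delta=\max\{1,\lfloor m/(4n)\rfloor\}$ and $t=\lfloor n/(4\Delta)\rfloor$, and put $r=t\Delta\ge n/8$. The graph consists of $t$ disjoint groups, padded with isolated vertices.

A group has left vertices $a_i,g_i$ and right vertices $b_i,h_i$, for $i\in\mathbb Z_\Delta$. Each $g_i$ and each $h_i$ also has a private neighbour of degree one. The group encodes $\Delta$ strings $z_i\in\{0,1\}^\Delta$, each containing at most one $1$, as follows. For every pair $(i,j)$:
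\begin{itemize}
\item if $z_{ij}=0$, we include the edges $a_ih_j$ and $g_{i+j}b_i$;
\item if $z_{ij}=1$, we include the edges $a_ib_i$ and $g_{i+j}h_j$.
\end{itemize}
In either case these edges occupy position $j$ in the arrays of $a_i$ and $b_i$, and position $i$ in the arrays of $h_j$ and $g_{i+j}$.

The graph is simple. It has $3r\le n$ non-isolated vertices on each side, and $t(2\Delta^2+2\Delta)\le n\Delta\le m$ edges. Its degrees do not depend on the strings, and each array entry depends on at most one bit. An array query can thus be simulated by two bit queries.

Some maximum matching contains all $2r$ pendant edges, and after their endpoints are removed only the edges $a_ib_i$ remain. The maximum matching size is therefore $2r$ plus the number of nonzero strings. Let $Y_0$ be the inputs with $\lfloor r/2\rfloor$ nonzero strings, and $Y_1$ those with one more. Fact~\ref{fact:adv} applies with $\mu_0\ge r\Delta/2$ and $\mu_1\ge r/2$, giving $\Omega(r\sqrt\Delta)=\Omega(\sqrt{mn})$.
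\end{proof}

\section{Towards the One-Sided Model}\label{sec:open}

Right vertices are queried in exactly one situation: when the heavy port supplied by Lemma~\ref{lem:main} lies on the right. This cannot be avoided by a better strategy in the deletion game.

Indeed, suppose that the player may pick only rows. The adversary names each of the first $\lfloor n/2\rfloor$ columns, as an $n\times1$ submatrix, until $\lfloor n/2\rfloor$ of its ones have been erased. Every row and every column retains at least $n/2$ ones, so a perfect matching survives $\lfloor n/2\rfloor^2$ erasures. A left-only algorithm must therefore choose its Hall violators with more care than ours, which can accept any violator that the cutting-plane method offers.

\begin{openprob}[Nisan \cite{Nis21}, Beniamini \cite{Ben22}]
Can $\BPM_n$ be computed deterministically with $\widetilde O(n)$ demand queries to left vertices alone?
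\end{openprob}

In a non-bipartite graph there is no distinguished side, and queries to arbitrary vertices are the natural model. Our potential relies on the fact that a Hall violator is a single cut, which a Tutte barrier is not.

\begin{openprob}
Can a maximum matching in a general graph be found with $\widetilde O(n)$ demand queries?
\end{openprob}

\begin{thebibliography}{BBEMN22}

\bibitem[Amb02]{Amb02} A.~Ambainis. Quantum lower bounds by quantum arguments. \emph{J. Comput. Syst. Sci.} 64, 2002.

\bibitem[BT20]{BT20} S.~Beigi and L.~Taghavi. Quantum speedup based on classical decision trees. \emph{Quantum} 4:241, 2020.

\bibitem[Ben22]{Ben22} G.~Beniamini. The approximate degree of bipartite perfect matching. \emph{CCC}, 2022. arXiv:2004.14318.

\bibitem[BBEMN22]{BBEMN22} J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay and D.~Nanongkai. Nearly optimal communication and query complexity of bipartite matching. \emph{FOCS}, 2022. arXiv:2208.02526.

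\bibitem[BBHT98]{BBHT98} M.~Boyer, G.~Brassard, P.~H{\o}yer and A.~Tapp. Tight bounds on quantum searching. \emph{Fortschr. Phys.} 46, 1998.

\bibitem[BCK+24]{BCK24} J.~van den Brand, L.~Chen, R.~Kyng, Y.~P.~Liu, S.~Meierhans, M.~Probst Gutenberg and S.~Sachdeva. Almost-linear time algorithms for decremental graphs: min-cost flow from duality. \emph{FOCS}, 2024.

\bibitem[DJLPY22]{DJLPY22} S.~Dong, H.~Jiang, Y.~T.~Lee, S.~Padmanabhan and G.~Ye. Decomposable non-smooth convex optimization with nearly-linear gradient oracle complexity. \emph{NeurIPS}, 2022.

\bibitem[DHHM06]{DHHM06} C.~D\"urr, M.~Heiligman, P.~H{\o}yer and M.~Mhalla. Quantum query complexity of some graph problems. \emph{SIAM J. Comput.} 35, 2006.

\bibitem[Gro96]{Gro96} L.~K.~Grover. A fast quantum mechanical algorithm for database search. \emph{STOC}, 1996.

\bibitem[Gr\"u60]{Gru60} B.~Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. \emph{Pacific J. Math.} 10, 1960.

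\bibitem[HK73]{HK73} J.~E.~Hopcroft and R.~M.~Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. \emph{SIAM J. Comput.} 2, 1973.

\bibitem[KVV04]{KVV04} R.~Kannan, S.~Vempala and A.~Vetta. On clusterings: good, bad and spectral. \emph{J. ACM} 51, 2004.

\bibitem[LW26]{LW26} J.~Li and A.~Wice. Preprint on augmenting-path maximum flow in almost $m+nF$ time, 2026. (Cited from memory, for attribution only.)

\bibitem[LL16]{LL16} C.~Y.-Y.~Lin and H.-H.~Lin. Upper bounds on quantum query complexity inspired by the Elitzur--Vaidman bomb tester. \emph{Theory Comput.} 12, 2016.

\bibitem[MMS26]{MMS26} S.~Mehra, S.~Mukhopadhyay and V.~Shah. Bipartite matching with few rounds of demand queries. arXiv:2610.18777, 2026.

\bibitem[Nis21]{Nis21} N.~Nisan. The demand query model for bipartite matching. \emph{SODA}, 2021. arXiv:1906.04213.

\end{thebibliography}

\end{document}
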